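\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Defn}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathcal R}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\N}{\mathcal N}
\renewcommand{\O}{\mathcal O}
\newcommand{\om}{\omega}
\newcommand{\vf}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\rk}{rk}
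\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\begin{center}
{\LARGE\bfseries Stability data and t-structures on\\[1mm] del Pezzo surfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\parbox{110mm}{\small\hspace*{1em}
We prove that a t-structure on the derived category of a del Pezzo surface is either obtained
from a shift of the tautological one by two tilts, or glued along a full exceptional
collection. As applications we show how to construct all bounded t-structures on these
surfaces, and we classify all t-structures on $D^b(\Coh\PP^2)$ in terms of torsion pairs.}
\end{center}

\section{Introduction}

\noindent Gorodentsev, Kuleshov and Rudakov \cite{GKR} proved that a finest t-stability on the
projective line is either standard or exceptional. They deduced that a bounded t-structure on
$D^b(\Coh\PP^1)$ is a tilt of a shift of $\Coh\PP^1$ or comes from an exceptional pair. These
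results have been extended to other hereditary categories, in particular to quivers and to some
weighted projective lines \cite{SR,Sun,RW,CLR}.

For projective surfaces the classifications known to us concern special t-structures.
Pirozhkov \cite{Pi} found all semiorthogonal decompositions of $D^b(\Coh\PP^2)$, that is, the
t-structures invariant under the shift. Li \cite{Li} described the principal component of the
space of Bridgeland stability conditions on $\PP^2$. All Bridgeland stability conditions are
known on surfaces with finite Albanese morphism \cite{FLZ}, and on ruled surfaces over curves of
positive genus, where Dutta and Vilches \cite{DV} showed that they are geometric or glued.

In this paper we treat arbitrary t-structures on an arbitrary complex del Pezzo surface $S$. We
assume no central charge, no finiteness condition on the core, and no boundedness. The main
result (Theorem \ref{main}) is that the alternative found for $\PP^1$ survives:
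\begin{quote}\itshape
every t-structure on $D^b(\Coh S)$ is either obtained from a shift of $\Coh S$ by two tilts, or
glued from t-structures on the subcategories generated by the two parts of a full exceptional
collection.
\end{quote}
The number two cannot be lowered. Moreover, all bounded t-structures arise from double tilts on
$S$ and on its blow-downs by two explicit operations (Theorem \ref{bounded}), and each of them is
an iterated tilt of $\Coh S$ (Corollary \ref{tilts}). For $\PP^2$ we list all t-structures
(Theorem \ref{plane}) and describe the t-stabilities (Theorem \ref{stab}).

Torsion pairs are the parameters of our lists, and we do not enumerate them: already for $\PP^2$
they include all torsion pairs of a wild quiver. For an unbounded glued t-structure on
$S\ne\PP^2$ we obtain only the reduction to the two smaller categories.

Section \ref{DEF} contains the definitions. In Section \ref{CUTS} we find all triangles that can
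destabilize a skyscraper sheaf. This is the analogue of \cite[Lemma 6.6]{GKR}. The idea of
studying such a triangle through an anticanonical curve is due to Pirozhkov \cite{Pi}, who used
it for semiorthogonal decompositions. Our count in a spectral sequence is modelled on the one
made by Kuleshov and Orlov \cite{KO} for exceptional objects.

In Sections \ref{CONN} and \ref{GLUE} we pass from these triangles to a gluing of the whole
t-structure. Here we borrow the use of Ext-projective objects from \cite{Sun} and of
perpendicular categories from \cite{GL}. The classification is completed in Section \ref{CLASS}.
Section \ref{PLANE} deals with $\PP^2$ and with t-stabilities.

\section{Definitions and basic examples}\label{DEF}

\noindent Let $S$ be a smooth complex projective surface with ample anticanonical class $-K$, and
let $\T=D^b(\Coh S)$. Functors, including restrictions, are derived. We write $\om=\O(K)$ and
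$X\om=X\otimes\om$, and we denote dimensions by $\hom$ and $\ext$. The symbols $D^{\le n}$,
$D^{\ge n}$ and $H^i$ refer to the tautological t-structure. Angle brackets denote the extension
closure, and $\tr(\,\cdot\,)$ the thick subcategory generated by some objects.

Degrees of curves are taken with respect to $-K$. A \emph{line} is a $(-1)$-curve. There are
finitely many lines and no other negative curves. If $K^2\ge2$, then $|-K|$ defines a finite
morphism. If $K^2=1$, it is a pencil of integral curves, and these are the only curves of degree
1 other than lines. An effective divisor $F$ of degree 2 with $F^2=0$ is a fibre of a conic
bundle $f\colon S\to\PP^1$. Such a bundle has a section, and its singular fibres are pairs of
lines. A sheaf $N$ is \emph{rigid} if $\Ext^1(N,N)=0$.

\begin{Thm}[\cite{KO}, see also \cite{Ku}]\label{KO}
A rigid torsion free sheaf on $S$ is a direct sum of exceptional vector bundles. An exceptional
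sheaf is either a vector bundle, slope stable with respect to $-K$, or a sheaf $\O_Z(b)$ on a
line $Z$. Every exceptional collection is a part of a full one.
\end{Thm}

We say that a complex has \emph{amplitude $\ge n$} at a point $y$ if near $y$ it is isomorphic to
a complex of vector bundles placed in degrees $\ge n$. Minimal resolutions and Serre duality give
\begin{equation}\label{points}
\begin{split}
\Hom^{\le0}(X,\O_y[-j])=0&\iff H^i(X)_y=0\ \text{ for all } i\ge j,\\
\Hom^{\le0}(\O_y[-j],Y)=0&\iff Y\text{ has amplitude }\ge j-1\text{ at }y.
\end{split}
\end{equation}

We write a t-structure as $(\U,\V)=(\T^{\le0},\T^{\ge1})$, or simply as $\U$. Every object $W$
has a \emph{truncation triangle} $X\to W\to Y$ with $X\in\U$, $Y\in\V$. The core is
$\U\cap\V[1]$. The duality $\DD=R\mathcal Hom(\,\cdot\,,\O)[2]$ fixes each $\O_y$, and
$(\DD\V,\DD\U)$ is the \emph{dual} t-structure. Recall that $\U'$ is a tilt of $\U$ at a torsion
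pair in the core if and only if $\U[1]\subset\U'\subset\U$ (see \cite{HRS,Po}).

\begin{Defn}
A t-structure is called standard if $D^{\le n-2}\subset\U\subset D^{\le n}$ for some $n$.
\end{Defn}

The following fact is essentially known (compare \cite{BS,FMT}).

\begin{Lem}\label{twotilts}
A t-structure is standard if and only if it is obtained from a shift of the tautological one by
two tilts.
\end{Lem}
\begin{proof}
Two tilts clearly give a standard t-structure. Let $D^{\le-2}\subset\U\subset D^{\le0}$. As
$\Coh S$ is noetherian, the closure $\N$ of $H^0(\U)$ under quotients and extensions is a torsion
class. The tilt $\U_1=\langle D^{\le-1},\N\rangle$ contains $\U$. Since $D^{\le-2}\subset\U$, for
$X\in\U$ we have $H^0(X)\in\U$, and then $N[1]\in\U$ for each quotient $N$ of $H^0(X)$. Hence
$\U_1[1]\subset\U$.
\end{proof}

A \emph{decomposition} $(\A,\R)$ is a semiorthogonal decomposition of $\T$ into two nonzero
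admissible subcategories, with $\Hom(\R,\A)=0$. It gives triangles $X_\R\to X\to X_\A$. Any
t-structures $\U_\A$ on $\A$ and $\U_\R$ on $\R$ define the t-structure
\[
\U=\langle\U_\A,\U_\R\rangle=\{X\mid X_\A\in\U_\A,\ X_\R\in\U_\R\},
\]
which is said to be \emph{glued along} $(\A,\R)$. By \cite[1.4.10, 1.4.12]{BBD}, a t-structure is
of this form if and only if $X_\R\in\U$ for all $X\in\U$. In this case $\A$ is closed under
truncations, and the dual t-structure is glued along $(\DD\A,{}^\perp\DD\A)$. Replacing $\U_\R$
by $\U_\R[\pm1]$ will be called a \emph{regluing}. Up to a shift, a regluing is a tilt. The dual
of a regluing is a regluing.

\begin{Defn}
A decomposition is called exceptional if $\A$ and $\R$ are generated by the initial and the final
part of a full exceptional collection. A t-structure is called exceptional if it is glued along
such a decomposition. It is glued along a line if moreover $\A$ or $\R$ equals $\tr(\O_Z(b))$ for
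a line $Z$.
\end{Defn}

By Theorem \ref{KO} it is enough that one of the components be generated by an exceptional
collection. Both properties of t-structures are preserved by duality. In the case of a line the
other component is equivalent to the derived category of the blow-down \cite{Or}. The trivial
t-structures $\U=0$ and $\U=\T$ are exceptional.

\begin{Lem}\label{proj}
Let $P$ be an exceptional object. Suppose that all shifts of $P$ lie in $\U$, or that
$P[-k]\in\U$ and $P\om[1-k]\in\V$ for some $k$. Then $\U$ is glued along $(P^\perp,\tr P)$.
\end{Lem}
\begin{proof}
We have $X_\R=\Hom^\bullet(P,X)\otimes P$. In the second case $\Hom^{>k}(P,X)=0$ for $X\in\U$ by
Serre duality. So $X_\R\in\U$ in both cases.
\end{proof}

\section{Destabilizing triangles of a point}\label{CUTS}

\begin{Defn}
A cut of a point $x\in S$ is a distinguished triangle $A\xrightarrow{v}\O_x\to B$ with $A\ne0$,
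$B\ne0$ and $\Hom^{\le0}(A,B)=0$.
\end{Defn}

We always put $Q=B[-1]$. Applying $\DD$ we get the \emph{dual} cut. Composition with $v$ gives
bijections
\begin{equation}\label{bij}
\Hom^i(A,A)\cong\Hom^i(A,\O_x),\qquad i\le0.
\end{equation}
In particular, $v$ does not vanish on any nonzero direct summand of $A$.

For a sheaf $N$ let $t(N)$ be the largest subsheaf supported on finitely many points and, if
$K^2=1$, finitely many anticanonical curves. We call $N$ \emph{clean} if $t(N)=0$. A clean sheaf
has local projective dimension at most 1.

\begin{Thm}\label{cuts}
Every cut, or its dual, has one of the following forms, where $Z$ is a line through $x$:
\begin{enumerate}
\item[\rm(I)] $A=\O_Z(b)$ and $B=\O_Z(b-1)[1]$;
\item[\rm(II)] $A=\O_Z(b)\oplus\O_Z(b)[-1]$;
\item[\rm(III)] $A$ is a clean sheaf, $v$ is surjective, and $\Hom^\bullet(A,B)=0$.
\end{enumerate}
\end{Thm}

We need two lemmas. The first is a form of Mukai's lemma \cite{Mu,KO}.

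\begin{Lem}\label{mukai}
Let $N$, $N'$ be sheaves with $\Ext^1(N,N')=0$.
\begin{enumerate}
\item If $N$ and $N'$ are isomorphic outside $x$, then $t(N)$ and $t(N')$ are supported at $x$,
and one of them is zero.
\item If $N=N'$, then the quotient of $N$ by its torsion is locally free.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $T\subset N$, $T'\subset N'$ be $t(N)$, $t(N')$ in the first case and the torsion subsheaves
in the second. Then $\Hom(T,N'/T')=0$, and $\Ext^2(N/T,T')=0$ by Serre duality. Hence the fibre
$\mathcal K$ of $R\Hom(N,N')\to R\Hom(T,N'/T')$ has $H^1(\mathcal K)=0$, and the triangle
\[
R\Hom(N/T,T')\to\mathcal K\to R\Hom(T,T')\oplus R\Hom(N/T,N'/T')
\]
shows that $\Ext^1(T,T')=\Ext^1(N/T,N'/T')=0$. The second statement now follows from Theorem
\ref{KO}. In the first case $c_1(T)=c_1(T')=-mK$ and $0\le\chi(T,T')=-m^2K^2$. So $T$ and $T'$
have finite length and $\Hom(T,T')=0$. Thus their supports are disjoint, although they coincide
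outside $x$.
\end{proof}

\begin{Lem}\label{e}
For a nonzero clean sheaf $N$ put $e(N)=\hom(N,N)-\hom(N,N\om)$. Then $e(N)\ge1$. If $N$ is rigid
and $e(N)=1$, then $N$ is exceptional.
\end{Lem}
\begin{proof}
There is a plane $\Lambda\subset H^0(\om^{-1})$ whose nonzero elements act injectively on $N$.
For $K^2=1$ this holds because $N$ is clean. For $K^2\ge2$ it holds because vanishing on a curve
imposes at least two conditions.

For $0\ne s\in\Lambda$ the subspace $s\Hom(N,N\om)$ is an ideal of $\End N$. Its elements are
nilpotent: otherwise $s$ would be surjective on a nonzero summand of $N$, which is impossible
since $-K$ is ample. So we have a bilinear map
$\Lambda\times\Hom(N,N\om)\to\operatorname{rad}\End N$ without zero divisors. By Hopf's lemma, the
image of such a map on nonzero complex spaces of dimensions $a$ and $b$ spans at least $a+b-1$
dimensions. Hence $e(N)\ge2$ if $\Hom(N,N\om)\ne0$. Otherwise $e(N)=\hom(N,N)$ and
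$\Ext^2(N,N)=0$.
\end{proof}

\begin{proof}[Proof of the theorem]
Put $A^i=H^i(A)$ and $Q^i=H^i(Q)$. Then $Q^i=A^i$ for $i\ne0,1$, and the sequence
\[
0\to Q^0\to A^0\to\O_x\to Q^1\to A^1\to0
\]
is exact. The spectral sequence
$E_2^{p,q}=\bigoplus_i\Ext^p(A^i,Q^{i+q})\Rightarrow\Hom^{p+q}(A,Q)$ has three columns, and its
limit vanishes in degrees $\le1$. So $\Ext^1(A^i,Q^i)=0$ for all $i$, the differential
$E_2^{0,0}\to E_2^{2,-1}$ is bijective, and $E_2^{0,1}\to E_2^{2,0}$ is injective. By Serre
duality,
\begin{align}
\sum\hom(A^i,Q^i)&=\sum\hom(Q^{i-1},A^i\om),\label{ss1}\\
\sum\hom(A^{i-1},Q^i)&\le\sum\hom(Q^i,A^i\om).\label{ss2}
\end{align}
Lemma \ref{mukai} applies to each pair $A^i$, $Q^i$.

\emph{Step 1: $H^0(v)\ne0$.} Otherwise $Q^0=A^0$ and $\O_x\subset Q^1$, so all $A^i$ are clean.
Then $\Ext^2(A^i,\O_x)=0$, and the maps $\Hom^{-i}(A,\O_x)\to\Hom(A^i,\O_x)$ are surjective. For
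$i\ge0$ they are zero by \eqref{bij}. Hence $A\in D^{\le-1}$ near $x$ and $v=0$, a contradiction.
Consequently $A^i=Q^i$ is rigid and clean for all $i\ne0$.

\emph{Step 2: we may assume that $A^0$ is clean.} If it is not, then $Q^0$ is clean and
$A^0=\O_x\oplus Q^0$, so $Q^0$ is rigid. The sheaf $H^0(\DD B)$ is an extension formed from
$\mathcal Ext^1(Q^0,\O)$ and $\mathcal Hom(Q^{-1},\O)$. By Lemma \ref{mukai}\,(2) it has no
subsheaf of finite length. By Lemma \ref{mukai}\,(1) for the dual cut it is clean, and we pass to
the dual cut.

\emph{Step 3.} Choose $s\in H^0(\om^{-1})$ vanishing at $x$ and acting injectively on all $A^i$.
For $K^2=1$ any nonzero $s$ vanishing at $x$ will do. For $K^2\ge2$ the anticanonical curves
through $x$ have no common component. Multiplication by $s$ on $A^0$ factors through an injection
$\psi\colon A^0\om\to Q^0$, whose cokernel is annihilated by $s$. Composition with $\psi$ or $s$
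embeds $\Hom(Q^{i-1},A^i\om)$ into $\Hom(A^{i-1},Q^i)$. So \eqref{ss1} and \eqref{ss2} give
\begin{equation}\label{count}
\sum_{i\ne0}e(A^i)\le\hom(Q^0,A^0\om)-\hom(A^0,Q^0),
\end{equation}
where $e(0)=0$. In the same way $\vf\mapsto\vf\psi$ embeds $\Hom(Q^0,A^0\om)$ into $\End A^0$. As
$s(x)=0$, the map $v\vf\psi$ vanishes on $Q^0$, so it is a multiple of $v$.

Suppose that $v\vf\psi=0$ for all $\vf$. Then $\Hom(Q^0,A^0\om)$ embeds into $\Hom(A^0,Q^0)$. By
\eqref{count} and Lemma \ref{e}, $A$ and $Q$ are sheaves. Now $\Hom(A,Q)=0$ implies
$\Ext^2(A,Q)=0$, and we have the form (III).

\emph{Step 4.} Suppose that $v\vf\psi=v$ for some $\vf$. Write $A^0=P\oplus N_0$, where $\vf\psi$
is invertible on $P$ and nilpotent on $N_0$. Then $v$ vanishes on $N_0$, so $Q^0=P'\oplus N_0$
with $P/P'=\O_x$. The map $\psi\colon P\om\to P'$ is a split injection. Its cokernel is
annihilated by $s$, hence is zero. So $P/sP\om$ has length 1, and, being clean, $P=\O_Z(b)$ for a
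line $Z$.

The right side of \eqref{count} now equals $1-e(N_0)$. If $N_0\ne0$, then $A=A^0$ has a summand
on which $v$ vanishes. So $N_0=0$. Either $A=P$, which is the form (I), or $A$ has exactly one
more cohomology sheaf $N=A^i$, and $N$ is exceptional by Lemma \ref{e}.

If $|i|\ge2$, then $N[-i]$ is a summand of $A$ on which $v$ vanishes, which is impossible. If
$i=1$, then \eqref{ss1} reads $\hom(P,N)=1$, whence $N=P$ by Theorem \ref{KO}. Since
$\Ext^2(P,P)=0$, we get the form (II). If $i=-1$, then $\DD B\in D^{\ge0}$, and $H^0(\DD B)$ is
clean as in Step 2. So the dual cut falls under the cases already treated.
\end{proof}

We call the cuts (I), (II) and their duals \emph{line cuts}. A cut (III) is \emph{positive} if
$\rk A>0$ and \emph{conic} if $\rk A=0$. The dual of a positive cut is called \emph{negative}.
The dual of a conic cut is conic, and the dual of a cut (I) is of the form (I). The list shows
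that:
\begin{itemize}
\item $A\in D^{\le0}$ for every cut except (II);
\item $[A]=[\O_x]$ in $K_0(S)$ for the dual of (II);
\item $B$ has amplitude $\ge-2$ everywhere unless the cut is a line cut.
\end{itemize}

\begin{Prop}\label{deform}
A cut {\rm(III)} belongs to a flat family of cuts $A_w\to\O_{z(w)}\to B_w$ of the same form, over
an irreducible variety $W$ such that $z\colon W\to S$ is smooth. For general $w$ the following
holds.
\begin{enumerate}
\item If the cut is conic, then $A_w=\O_F(b)$ for a smooth fibre $F$ of a conic bundle.
\item If the cut is positive, then $A_w$ is a vector bundle $G$ independent of $w$, with
$\Ext^{>0}(G,G)=0$. Its distinct indecomposable summands form an exceptional collection.
\end{enumerate}
\end{Prop}
\begin{proof}
Let $\rho=\rk A$. We have $\Ext^i(A,A)\cong\Ext^i(A,\O_x)$ for all $i$, so $\Ext^2(A,A)=0$. Hence
$A$ belongs to a flat family of sheaves over a smooth variety $\Theta$ with surjective
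Kodaira--Spencer map. Near the given point of $\Theta\times S$ the family has a minimal
resolution $d\colon\O^m\to\O^{m+\rho}$. Let $W$ be given by the $m$ equations
$\xi\circ d(\theta,z)=0$ in the variables $\theta\in\Theta$, $z\in S$, $\xi\in(\CC^{m+\rho})^*$.
At the point defined by $v$, their derivative along $\Theta$ is the surjection
\[
T\Theta\to\Ext^1(A,A)\to\Ext^1(A,\O_x)=\CC^m.
\]
So $W$ is smooth over $S$ near this point, of dimension $\dim\Theta+\rho+2$. By semicontinuity
and Lemma \ref{mukai}, a neighbourhood of this point is the required family.

Now let $A=A_w$ with $w$ general. The point $z$ lies on no line, and it lies on a smooth curve
$C\in|-K|$ whose equation acts injectively on $A$. Write $A|_C=M\oplus T$. Here $M$ is a bundle
of rank $\rho$, and $T$ is a torsion sheaf of length $\lambda$ with $n$ indecomposable summands
at $z$. Then $\hom(A,\O_z)=\rho+n$, $\ext^1(A,\O_z)=n$ and $\hom(T,T)\ge\lambda+n(n-1)$. Therefore
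\begin{equation}\label{curve}
\begin{split}
\hom(M,M)+\rho\lambda+\lambda+n(n-1)&\le\hom(A,A|_C)\\
&\le\hom(A,A)+\ext^1(A,A\om)=\rho+2n.
\end{split}
\end{equation}

If $\rho=0$, then the degree $\lambda$ of $c_1(A)$ is at most $3n-n^2\le2$. Also
$c_1(A)^2=-\chi(A,A)=0$, so $\lambda$ is even. This proves the first statement.

Let $\rho>0$. If $n\ge1$, then \eqref{curve} gives $n=\lambda=1$. Since no line passes through
$z$, the sheaf $A$ is torsion free, and $z$ is one of its finitely many singular points. If this
happened for general $w$, we would have $\dim W\le\dim\Theta+\hom(A,\O_z)=\dim\Theta+\rho+1$,
which is false. So $n=0$, and \eqref{curve} gives $\lambda=0$. Thus $A$ is rigid and torsion
free. By Theorem \ref{KO} it is a sum of stable exceptional bundles, which we order by slope.
Being rigid, it does not depend on the general point $w$.
\end{proof}

Negative cuts deform as well, by duality. For any conic cut, $c_1(A)$ is the class of a fibre of
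a conic bundle, so $A$ and $Q$ are pure sheaves of rank one on each component of the fibre through
$x$. We call $b=\chi(A)-1$ the \emph{degree} of the cut. If $x$ is a smooth point of the fibre,
then $\End A=\CC$ by \eqref{bij}, so $A$ is a line bundle of degree $b$ on the fibre.

\section{Connections between cuts and t-structures}\label{CONN}

\noindent Fix a t-structure $(\U,\V)$. We say that $x$ is \emph{cut at level $j$} if $\O_x[-j]$
lies neither in $\U$ nor in $\V$. Its truncation triangle then gives a cut with $A[-j]\in\U$ and
$B[-j]\in\V$. Define the following elements of $\ZZ\cup\{\pm\infty\}$:
\begin{gather*}
u=\sup\{i\mid\rk H^i(X)>0,\ X\in\U\},\qquad l=\inf\{i\mid\rk H^i(Y)>0,\ Y\in\V\},\\
p=\sup\{j\mid\O_y[-j]\in\U\text{ for all }y\in S\}.
\end{gather*}
By \eqref{points}, for every point $y$,
\begin{equation}\label{range}
\O_y[-j]\notin\V\ \text{ if }j\le u,\qquad\O_y[-j]\notin\U\ \text{ if }j\ge l+2.
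\end{equation}

Consider a cut of level $j$ which is not a line cut. Its deformations need not be truncation
triangles. However, by semicontinuity, for fixed $X\in\U$ and $Y\in\V$ we have
\begin{equation}\label{generic}
\Hom^{\le0}(A_w[-j],Y)=\Hom^{\le0}(X,B_w[-j])=0\quad\text{for general }w.
\end{equation}
For a positive cut this implies $G[-j]\in\U$. Its general deformation $G\to\O_z\to B_z$ is the
triangle of the decomposition $(G^\perp,\tr G)$, so it depends only on $z$.

\begin{Lem}\label{conic}
Suppose there is a conic cut of level $0$ and degree $b$. Then $u\ge-1$ and $l\le-1$. For
$X\in\U$ and a general fibre $F$, the sheaf $H^0(X|_F)$ is a sum of copies of $\O_F(b)$. Every
conic cut of level $j\ge0$ belongs to the same conic bundle and has degree $b$.
\end{Lem}
\begin{proof}
The normal bundle of $F$ is trivial, so \eqref{generic} becomes
\begin{equation}\label{fibre}
\Hom_F^{\le-1}(\O_F(b),Y|_F)=0,\qquad\Hom_F^{\le1}(X|_F,\O_F(b-1))=0.
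\end{equation}
As $X|_F$ is the sum of its shifted cohomology sheaves, the statement on $H^0(X|_F)$ follows.

Let $L_c$ be a line bundle on $S$ of degree $c$ on $F$, and let $X_c\to L_c[1]\to Y_c$ be the
truncation triangle. If $u\le-2$, its first map is zero on a general $F$. Then $\O_F(b)[1]$ is a
summand of $Y_b|_F$, contrary to \eqref{fibre}. For $c=b-1$ the first map is zero on $F$ by
\eqref{fibre}. So $\O_F(b-1)[1]$ is a summand of $Y_{b-1}|_F$, and $l\le-1$.

Let $A'$ come from a conic cut of level $j\ge0$, with fibre class $F'$ and degree $b'$. Then
$\Ext^1(A',Q)=0$, so $F\cdot F'=-\chi(A',Q)\le0$ and the conic bundles coincide. Applying
\eqref{generic} for this cut to $Y_{b-1}$, we get $H^{\le j}(\O_F(b-1-b'))=0$. For $j\ge1$ this
means $b'=b$. For $j=0$ it means $b'\ge b$, and equality follows by symmetry.
\end{proof}

\begin{Lem}\label{line}
\begin{enumerate}
\item Every cut of level $j\ge u+2$ is a line cut.
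\item If a cut of some level has the form {\rm(I)} or {\rm(II)}, then $\U$ is glued along
$(P^\perp,\tr P)$, where $P=\O_Z(b)$. Hence a t-structure with a line cut is glued along a line.
\end{enumerate}
\end{Lem}
\begin{proof}
A positive cut has $\rk H^0(A)>0$, and a negative one has $\rk H^{-1}(A)>0$. Together with Lemma
\ref{conic} this gives the first statement.

For the form (I) the second statement is Lemma \ref{proj}. Consider a cut (II) of level 0. By the
same lemma we may assume that there is a largest $k\ge1$ with $P[-k]\in\U$. The point $x$ is cut
at level $k$. This cut is not of the form (II), since its first term $A'$ satisfies
$A'[-k]=P[-k]\oplus X$, where $X\in\U$ is the truncation of $P[-k-1]\notin\U$. (We used that
$B[-k]$ and $B[-k-1]$ lie in $\V$.) Hence $X\in D^{\le k}$. So the map $X\to P[-k-1]$ is zero, and
$X=0$. Thus the cut of level $k$ has the form (I). The last assertion follows by duality.
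\end{proof}

\begin{Lem}\label{mono}
Let $\U$ be not glued along a line. If $x$ has a positive cut of level $0$, then it has a
positive cut of every level $j$ with $0\le j\le u$.
\end{Lem}
\begin{proof}
By \eqref{range} there is a cut $A'\to\O_x\to B'$ of level $j$, and $\Hom^{\le0}(A',B)=0$. The
bases of the deformations of both cuts are smooth over $S$. Using their fibre product, we get
general deformations over the same point $z$, for which this vanishing persists. So
$A'_{w'}\to\O_z$ factors through the bundle $G$. This map is nonzero on $H^0$. But for a general
conic or negative cut, $H^0(A'_{w'})$ is a torsion sheaf.
\end{proof}

\begin{Prop}\label{excess}
Let $\U$ be not glued along a line, and let $u\le-1$. Then all line bundles lie in $\V$.
\end{Prop}
\begin{proof}
By Lemma \ref{line} there are no cuts of level $\ge1$. So \eqref{points} gives:
\begin{quote}
$(*)$ if $X\in\U$ and $H^k(X)_y\ne0$ with $k\ge1$, then $\O_y[-k]\in\U$, and all objects of $\V$
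have amplitude $\ge k-1$ at $y$.
\end{quote}
Suppose that a line bundle $L$ is not in $\V$. We shall show that $\U$ is glued along a line. Put
$\Sigma=\{y\mid\O_y[-1]\in\U\}$, and let $\N$ be the class of sheaves $T$ with $T[-1]\in\U$.
They are torsion sheaves supported in $\Sigma$. The objects of $\V$ have amplitude $\ge0$ on
$\Sigma$, so $\Hom^{\le0}(T',\V)=0$ for every subsheaf $T'$ of $T\in\N$. Therefore $\N$ is closed
under quotients as well as extensions.

\emph{Step 1.} Let $X\to L\to Y$ be the truncation triangle. Generically $Y=L\oplus X[1]$. So
$l\le0$, and $\U\subset D^{\le1}$ by $(*)$. Since $\Hom(X,L)\ne0$ and $H^0(X)$ is torsion,
$T_L=H^1(X)\ne0$. By $(*)$ we get $l=0$, so $X$ is generically zero.

Near $\Sigma$ we have $Y\in D^{\ge0}$, hence $H^{\le0}(X)=0$ there. So $T_L[-1]$ is a direct
summand of $X$, and $T_L\in\N$. Near $\Sigma$ the object $Y$ is a sheaf of amplitude $\ge0$, that
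is, a line bundle. Thus $T_L=L(D)|_D$ for an effective divisor $D\ne0$, and $Y=L(D)$ near $D$. Now
\[
H^0(\O_D(D))=\Ext^1(T_L,Y)=0,
\]
so $h^0(\O(D))=1$. By the Riemann--Roch theorem, a curve other than a line moves, and so does the
sum of two distinct meeting lines. Hence $D$ is supported on disjoint lines.

\emph{Step 2.} For $T\in\N$ and a sufficiently ample $L'$ there is a map $T[-1]\to L'$ which is
nonzero at the generic point of each curve in $\Supp T$. It factors through the truncation of
$L'$. By Step 1 for $L'$, the curves in $\Supp T$ are disjoint lines.

Fix a line $Z\subset D$. Some $\O_Z(c)$ is a quotient of $T_L$ and lies in $\N$. For $c\ll0$ we
have $\Ext^1(\O_Z(c),Y)\ne0$. So there is a least $b$ with $P=\O_Z(b)\in\N$. The object $P[-1]$
lies in the core, because $\U\subset D^{\le1}$.

\emph{Step 3: $P[-1]$ is simple in the core.} Let $0\to X'\to P[-1]\to N\to0$ be exact in the
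core, with $X'\ne0$. As $u\le-1$ and $l=0$, both $X'$ and $N$ are generically zero. Since
$N[-1]\in\V$, near $\Sigma$ the objects $N[-1]$ and $X'$ lie in $D^{\ge1}$. So $X'$ is the sum of
$T[-1]$, where $T\in\N$, and an object supported outside $\Sigma$. A summand of $X'$ supported
outside $Z$ must vanish. By Step 2 for $T\oplus P$ we conclude that $X'=T[-1]$ and
$\Supp T\subset Z$.

By the choice of $b$, the map $T\to P$ is surjective and $\Hom(T,\O_Z(b-1))=0$. So $N$ is the
kernel of $T\to P$. Since $\Ext^1(P,\O_Z(b-1))=0$, we get $\Hom(N,\O_Z(b-1))=0$. Let $I$ be the
ideal of $Z$. Then $N/IN$ is a quotient of a sum of copies of $P$. The same holds for all
$I^kN/I^{k+1}N$, as $I/I^2=\O_Z(1)$. Hence $N[-1]\in\U\cap\V=0$.

Finally let $\A=\tr P$. For $W\in\U$ the object $W_\A=\Hom^\bullet(W,P)^*\otimes P$ lies in $\U$.
By Step 3 the map $W\to W_\A$ is an epimorphism on the zeroth cohomology with respect to $\U$.
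So $W_\R\in\U$, and $\U$ is glued along a line.
\end{proof}

\section{Construction of gluings}\label{GLUE}

\noindent For a decomposition $(\A,\R)$, let $X^\sharp\to X$ be the projection to ${}^\perp\R$,
and let $Y\to Y^\flat$ be the projection to $\A^\perp$. Their cones lie in $\R$ and in $\A$
respectively. The functor $\sharp$ is an equivalence $\A\to{}^\perp\R$ with inverse
$X\mapsto X_\A$. We have
\begin{equation}\label{adj}
\begin{gathered}
\Hom^i(X,Y_\A)=\Hom^i(X^\sharp,Y),\qquad\Hom^i(X_\R,Y)=\Hom^i(X,Y^\flat),\\
\Hom^{i+1}(X_\A,Y_\R)=\Hom^i(X^\sharp,Y^\flat).
\end{gathered}
\end{equation}
For the last equality take the triangle $W\to Y_\R\to Y^\flat$ with $W\in\A$. Both sides are then
equal to $\Hom^{i+1}(X_\A,W)$.

\begin{Prop}\label{criterion}
Suppose that an exceptional decomposition $(\A,\R)$ has the following properties:
\begin{enumerate}
\item[\rm(a)] $\A$ is closed under truncations;
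\item[\rm(b)] $(\O_y)_\R\in\U$ for all $y\in S$;
\item[\rm(c)] for each $X\in\U$ we have $\Hom^{\le0}(X,(\O_y)_\A)=0$ for general $y$;
\item[\rm(d)] $\R$ contains a nonzero vector bundle, and $(\O_y)_\A\ne0$ for general $y$.
\end{enumerate}
Then $\U$ is exceptional. If $u=0$, then some regluing of $\U$ along an exceptional decomposition
has invariants $u'\le-1$, $l'\ge\min(l,-2)$ and $p'\ge\min(p,-1)$.
\end{Prop}
\begin{proof}
\emph{Step 1.} By (a), $X_\A\in\U$ for all $X\in\U$. So $\U^\sharp=(\U\cap\A)^\sharp$ is a
t-structure on ${}^\perp\R$, and hence defines one on $\T$. For $W\in\A$ with $\U$-truncation
$X\to W$, the $\U^\sharp$-truncation is $X^\sharp\to W$. By (c) and \eqref{adj},
$u(\U^\sharp)\le-1$. We shall enlarge $\R$ so as to get $\U^\sharp\subset D^{\le0}$.

Suppose that $\U^\sharp\not\subset D^{\le0}$. By (d), no object of ${}^\perp\R$ has the class of
a point. So $\U^\sharp$ cuts some point at level 1, and this cut is not dual to (II). By Lemma
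\ref{line} there is a sheaf $P=\O_Z(b)$ with $P[-1]\in\U^\sharp$, such that $P^\perp$ is closed
under $\U^\sharp$-truncations. Put $\R_1=\tr(\R,P)$ and $\A_1=\A\cap P^\perp$.

Since $\Hom^\bullet(P,X^\sharp)=\Hom^\bullet(P,X)$, the new decomposition satisfies (a). The
object $(\O_y)_{\R_1}$ is an extension formed from $(\O_y)_\R$ and
$\Hom^\bullet(P,\O_y)\otimes P_\A$. The latter is zero for $y\notin Z$, and is
$P_\A\oplus P_\A[-1]\in\U$ for $y\in Z$. So (b)--(d) are preserved too. The rank of $K_0(\R)$
has increased, so after finitely many steps $\U^\sharp\subset D^{\le0}$.

\emph{Step 2.} We claim that
\begin{equation}\label{vanish}
\Hom^{\le1}(X_\A,Y_\R)=0\quad\text{if $X\in\U$ and $Y^\flat$ has amplitude $\ge-1$ everywhere.}
\end{equation}
By Serre duality $X^\sharp\om\in\A$. So
$\Hom^\bullet(X^\sharp,Y^\flat)=\Hom^\bullet(X^\sharp\otimes\O_C,Y^\flat)$ for $C\in|-K|$. For
general $C$ the complex $X^\sharp\otimes\O_C$ lies in $D^{\le0}$, its $H^0$ has finite length,
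and its $H^{-1}$ is torsion. Hence it has no maps of degree $\le0$ to a complex of vector bundles
placed in degrees $\ge-1$. The claim follows from \eqref{adj}.

By (b), \eqref{adj} and \eqref{points}, the claim applies to all $X\in\U$ and $Y\in\V$. It shows
that $\Hom(X,Y_\A)=\Hom(X_\A,Y_\A)$ is a quotient of $\Hom(X_\A,Y)=0$. So $Y_\A\in\V$, and then
$Y_\R\in\V$. Likewise $\Hom(X_\R,Y)=\Hom(X_\R,Y_\R)$ is a quotient of $\Hom(X,Y_\R)=0$. Thus
$X_\R\in\U$, and $\U$ is glued along $(\A,\R)$.

\emph{Step 3.} Let $u=0$ and $\U'=\langle\U\cap\A,\ (\U\cap\R)[1]\rangle$. The bound for $p'$
follows from (b). If $Y\in\V'$, then $Y^\flat$ has amplitude $\ge-2$ by (b), and the fibre of
$Y\to Y^\flat$ lies in $\V$. This gives the bound for $l'$.

If $y$ is on no line, then $\O_y^\flat$ is zero, or is $\O_y$, or is the last term of a cut which
is not a line cut. So it has amplitude $\ge-2$, and \eqref{vanish} applies to $Y=\O_y[-1]$.
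Together with (c) this gives $\Hom^{\le0}(X,\O_y)=0$ for $X\in\U\cap\A$ and general $y$. Hence
$u'\le-1$.
\end{proof}

\begin{Prop}\label{top}
Let $\U$ be not glued along a line, and let $u=0$. Suppose that some cut of level $0$ is
positive, or that cuts of level $0$ exist and all of them are conic. Then there is an exceptional
decomposition satisfying {\rm(a)--(d)}.
\end{Prop}
\begin{proof}
In both cases $l\le-1$, so no $\O_y[-1]$ lies in $\U$. By Lemma \ref{line} there are no cuts of
level $\ge2$. Hence $\U\subset D^{\le1}$.

\emph{The positive case.} Put $\R=\tr G$, where $G\in\U$ is the bundle of Proposition
\ref{deform}. Then (d) is clear, and (c) follows from \eqref{generic}. The algebra $\End G$ has
finite global dimension, and $\R$ is its derived category \cite{Bo}. The object $(\O_y)_\R$
corresponds to the module $\Hom(G,\O_y)$, and a projective resolution of this module gives (b).

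Let $X\in\U$. Take a general $C\in|-K|$, a general $z\in C$, and the exact sequence
\[
0\to G\om\to B_z[-1]\to M\to0,\qquad M=\ker(G|_C\to\O_z).
\]
The complex $X|_C$ lies in $D^{\le1}$ and its $H^1$ has finite length, so
$\Hom^{\le-1}(X,M)=0$. By \eqref{generic} we get $\Hom^{\le0}(X,G\om)=0$, that is,
$\Hom^{\ge2}(G,X)=0$. Now let $X\to W\to Y$ be the truncation triangle of $W\in G^\perp$. The
space $\Hom^i(G,Y)=\Hom^{i+1}(G,X)$ vanishes both for $i\le0$ and for $i\ge1$. This proves (a).

\emph{The conic case.} Let $A\to\O_x\to Q[1]$ be a conic cut of level 0 and degree $b$. Denote
its conic bundle by $f$ and the fibres by $F_t$.

First we show that all cuts of level 1 are conic. They are not positive, since $u=0$. A negative
one would deform to cuts $A_z\to\O_z\to G'[2]$ with a bundle $G'$ such that $G'[1]\in\V$.
Applying \eqref{generic} to $Y=Q[1]$, with $z\notin\Supp Q$, we would get $\chi(G',Q)=0$. Then
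$\chi(A,G')=\chi(G',A\om)=-\rk G'<0$, contrary to $\Hom(A,G'[1])=0$. By Lemma \ref{conic}, all
cuts of levels 0 and 1 belong to $f$ and have degree $b$.

If one point of a fibre is cut at one of these levels, then all its points $y$ are, because
$\Hom(A,\O_y)\ne0$ and $\Hom(\O_y,B)\ne0$ for that cut. So there are three kinds of fibres:
\begin{enumerate}
\item[$(\alpha)$] all points are cut at level 1;
\item[$(\beta)$] all points are cut at level 0, and none at level 1;
\item[$(\gamma)$] $\O_y\in\U$ and $\O_y[-1]\in\V$ for all points $y$.
\end{enumerate}
Near a fibre of the last two kinds, the objects of $\U$ lie in $D^{\le0}$.

We choose on each $F_t$ a line bundle $A_t\in\U$ of degree $b$. In the cases $(\alpha)$ and
$(\beta)$ we take it from the cut of a smooth point of $F_t$, of level 1 and 0 respectively.

Let $F_t$ be of the kind $(\gamma)$. The objects of $\V$ have amplitude $\ge-1$ along $F_t$, so
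$l=-1$. Take $X_0\in\U$ with $\rk H^0(X_0)>0$, and a line bundle $L$ of degree $b$ on the fibres.
Twisting $L$ by many fibres and using Lemma \ref{conic}, we get a map $X_0\to L$ which is nonzero
on a general fibre $F$. Let $X\to L\to Y$ be the truncation triangle. Then
$H^0(X|_F)=\O_F(b)^{\oplus r}$ maps onto $L|_F$, so $Y|_F=\O_F(b)^{\oplus(r-1)}[1]$. By
\eqref{fibre}, $Y|_F=0$.

The same holds for the truncation triangle $X'\to L(F)\to Y'$. So for general $F$, the cone of the
map $X\to X'$ induced by the equation of $F$ has the summand $\O_F(b)$. Hence
$X|_F=\O_F(b)\in\U$, and therefore $X(F)\in\U$. It follows that the cone $A_t=X|_{F_t}$ of
$X\to X(F_t)$ lies in $\U$. Near $F_t$ the complex $X$ lies in $D^{\le0}$ and has amplitude
$\ge0$. So $A_t$ is a line bundle of degree $b$.

Twisting by components of singular fibres, we find a line bundle $E$ on $S$ with
$E|_{F_t}\cong A_t$ for all $t$. Put
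\[
\R=\tr(E,E(F))=E\otimes f^*D^b(\Coh\PP^1),\qquad a(X)=f_*(E^{-1}\otimes X).
\]
Then $\A$ is the kernel of $a$, and $(\O_y)_\R=A_{f(y)}$. So (b) and (d) hold, and (c) is
\eqref{fibre}.

Let $X\to W\to Y$ be the truncation triangle of $W\in\A$, so that $a(Y)=a(X)[1]$. By (b), $a(Y)$
has amplitude $\ge0$ on $\PP^1$. By Lemma \ref{conic}, $a(X)$ is generically in $D^{\le0}$. Hence
$a(Y)$ is torsion and lies in $D^{\ge1}$, and $a(X)\in D^{\ge2}$. Thus $a(X)$ vanishes at $t$
unless $F_t$ is of the kind $(\alpha)$. In that case its only possible cohomology is
$R^1f_*(E^{-1}\otimes H^1(X))$, whose fibre at $t$ is dual to $\Hom(H^1(X),A_t\om)$. But $A_t\om$
embeds into the sheaf $Q_t$ of the chosen cut of level 1, and $Q_t\in\V$. So this space embeds
into $\Hom(X,Q_t[-1])=0$. Hence $a(X)=0$, which proves (a).
\end{proof}

\begin{Prop}\label{infinite}
Let $\U$ be not glued along a line, and let $u=+\infty$. Suppose that some cut is positive, or
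that cuts exist and all of them are conic. Then $\U$ is exceptional.
\end{Prop}
\begin{proof}
We may assume that the given cut has level 0. By Lemma \ref{proj} it is enough to find an
exceptional bundle all of whose shifts lie in $\U$.

In the positive case Lemma \ref{mono} gives, for each $j\ge0$, a bundle $G_j$ with
$G_j[-j]\in\U$, and cuts $G_j\to\O_z\to Q_j[1]$ of general points. By (III) and \eqref{generic},
$\Hom^\bullet(G_k,Q_j)=0$ for $k\ge j$ and general $z$. The linear spans of the classes $[G_k]$,
$k\ge j$, in $K_0(S)\otimes\mathbb Q$ stabilize. So for large $j$,
\[
\chi(G_j,Q_{j+1})=\chi(G_{j+1},Q_j)=0.
\]
Let $C\in|-K|$ be a smooth curve through $z$, and put $M_j=\ker(G_j|_C\to\O_z)$. By the
Riemann--Roch theorem, these equalities imply that $M_j$ and $M_{j+1}$ have equal slopes.

These bundles are simple, hence stable. Indeed, $Q_j|_C=M_j\oplus\O_z$ and
$\Ext^i(Q_j,Q_j)=\Ext^{i+1}(\O_z,Q_j)$, so as in \eqref{curve} we get
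\[
\hom(M_j,M_j)+\rk G_j+1\le\hom(Q_j,Q_j)+\ext^1(Q_j,Q_j)=\rk G_j+2.
\]
The map $G_{j+1}\to\O_z$ lifts to $g\colon G_{j+1}\to G_j$. It induces a nonzero map
$M_{j+1}\to M_j$, which must be an isomorphism. So $g$ is an isomorphism along the ample curve
$C$, and hence everywhere. Thus $G_j$ does not depend on large $j$, and any of its exceptional
summands will do.

In the conic case all points are cut at all levels $j\ge1$, by Lemma \ref{conic} and
\eqref{range}. For a smooth point $y\in F_t$ we get line bundles $A_j$ of degree $b$ on $F_t$,
with $A_j[-j]\in\U$ and $\Hom(A_j,A_1(-y))=0$. Only finitely many line bundles of degree $-1$ on
$F_t$ have no sections. So some $A_j$ occurs infinitely often, and all its shifts lie in $\U$.
Take a line bundle $E$ on $S$ with these restrictions to all fibres. Then
$f_*(E^{-1}\otimes Y)=0$ for $Y\in\V$, so all shifts of $E$ lie in $\U$.
\end{proof}

\section{Classification of t-structures on $D^b(\Coh S)$}\label{CLASS}

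\begin{Thm}\label{main}
Let $S$ be a complex del Pezzo surface of any degree. Every t-structure on $D^b(\Coh S)$ is
standard or exceptional.
\end{Thm}
\begin{proof}
Write the given t-structure as the dual of $(\U,\V)$. We may assume that $\U$ is not glued along
a line.

Suppose that $u\le p$. If $u=+\infty$, then $\V=0$ by \eqref{points}. If $u=-\infty$, then $\U=0$
by Proposition \ref{excess}. Otherwise we shift so that $u=0$. Then all $\O_y$ lie in $\U$, and
by Proposition \ref{excess} we have $L[-1]\in\V$ for all line bundles $L$. The first fact gives
$\DD\V\subset D^{\le-1}$. The second shows that $\DD\V$ contains all $L[3]$, whence
$\DD\U\subset D^{\ge-2}$ and $D^{\le-3}\subset\DD\V$. So the dual of $\U$ is standard.

Suppose that $u>p$. By \eqref{range} there are cuts of every level $j$ with $p<j\le u$. If some
cut is positive, or if all cuts are conic, then $\U$ is exceptional. For finite $u$ this follows
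from Lemma \ref{mono} and Propositions \ref{top} and \ref{criterion}. For infinite $u$ it is
Proposition \ref{infinite}. If some cut is negative, the same argument applies to the dual
t-structure, which has a positive cut.
\end{proof}

\begin{Rem}\upshape
One tilt is not enough. The dual of the tautological t-structure has $\O_x$ and $\O[2]$ in its
core, so it is not a tilt of a shift of $\Coh S$. It is not exceptional either. Indeed, if the
tautological t-structure were glued, $\A\cap\Coh S$ would be a nonzero Serre subcategory, so it
would contain some $\O_x$. All objects of $\R$ would then vanish near $x$. Hence $\A$ would
contain a sheaf of positive rank, and with it all $\O_y$, which forces $\R=0$.
\end{Rem}

For bounded t-structures we can also say where the exceptional ones come from.

\begin{Thm}\label{bounded}
Every bounded t-structure on $D^b(\Coh S)$ is obtained, by finitely many regluings along
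exceptional decompositions, either from a standard t-structure, or from a t-structure glued from
bounded t-structures on $\tr(\O_Z(b))$ and on the blow-down of $S$ along a line $Z$.
\end{Thm}
\begin{proof}
Again write the given t-structure as the dual of $(\U,\V)$. A bounded t-structure on a smooth
projective variety lies between two shifts of the tautological one \cite[Section 2.2]{Sun}. So
$u$, $l$ and $p$ are finite. Put $\delta=u-l$; this number does not change under duality.

If $\U$ is glued along a line, we are done. If it is not and $u\le p$, then its dual is standard
by the previous proof. In the remaining case we shall find a regluing which lowers the pair
$(\max(\delta,1),\ u-p)$ lexicographically. Both entries are positive in this case, so the
process stops.

Shift so that $u=0$. Then $p\le-1$, and there are cuts of level 0. If one of them is positive, or
all are conic, Propositions \ref{top} and \ref{criterion} give a regluing with
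$\delta'\le\max(\delta-1,1)$ and $u'-p'<u-p$. Otherwise one of them is negative, so $l\le-2$ and
$\delta\ge2$. The dual t-structure has a positive cut. Lemma \ref{mono} and the same two
propositions, applied to the dual, give a regluing with $\delta'\le\delta-1$.
\end{proof}

Conversely, both operations of the theorem always produce bounded t-structures. So by induction
on the Picard number, the theorem constructs all bounded t-structures from double tilts.

\begin{Cor}\label{tilts}
Every bounded t-structure on $D^b(\Coh S)$ is obtained from a shift of the tautological one by
finitely many tilts.
\end{Cor}
\begin{proof}
By Theorem \ref{bounded} and Lemma \ref{twotilts} we may assume that the t-structure is glued
along a line $Z$. Let $\pi\colon S\to S'$ be the blow-down. After a twist by a line bundle, the
decomposition is $(\pi^*D^b(\Coh S'),\tr P)$ with $P=\O_Z$, or $(\tr P,\pi^*D^b(\Coh S'))$ with
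$P=\O_Z(-1)$.

A tilt on one component gives a tilt of the glued t-structure. By induction on the Picard number
we reduce to $\U=\langle\pi^*D^{\le0},\ P[i]\ (i\ge0)\rangle\subset D^{\le0}$. Then $\V$ is
generated by $\pi^*D^{\ge1}$ and $\O_Z(-1)[i]$, $i\le1$, in the first case, and by
$\O(Z)\otimes\pi^*D^{\ge1}$ and $\O_Z(-1)[i]$, $i\le-1$, in the second. So $\V\subset D^{\ge-1}$,
and $\U$ is standard.
\end{proof}

\section{Stability data for $D^b(\Coh\PP^2)$}\label{PLANE}

\noindent An exceptional pair $(E_0,E_1)$ of bundles on $\PP^2$ has $\Ext^{>0}(E_0,E_1)=0$ and
$n=\hom(E_0,E_1)\ge3$ (see \cite{GR}). So $\tr(E_0,E_1)$ is the derived category of
representations of the quiver with two vertices and $n$ parallel arrows, and $E_0$, $E_1$ are the
projective ones \cite{Bo}. We call a tilt of a shift of this category of representations a
\emph{Kronecker t-structure} of the pair. For $k\in\ZZ\cup\{\pm\infty\}$ let $E[\ge k]$ be the set
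of all $E[i]$ with $i\ge k$.

\begin{Thm}\label{plane}
The t-structures on $D^b(\Coh\PP^2)$ are exactly the following:
\begin{enumerate}
\item[\rm(A)] the double tilts of the shifts of $\Coh\PP^2$;
\item[\rm(B)] $\langle\mathcal K,\ E[\ge k]\rangle$, where $(E,E_0,E_1)$ or $(E_0,E_1,E)$ is a
full exceptional collection of bundles, and $\mathcal K$ is a Kronecker t-structure of
$(E_0,E_1)$;
\item[\rm(C)] $\langle E_0[\ge k_0],\ E_1[\ge k_1],\ E_2[\ge k_2]\rangle$, where $(E_0,E_1,E_2)$
is a full exceptional collection of bundles.
\end{enumerate}
Here $k,k_0,k_1,k_2\in\ZZ\cup\{\pm\infty\}$ are arbitrary.
\end{Thm}
\begin{proof}
Those of the forms (B) and (C) are t-structures by gluing. The t-structures on $\tr E$ are the
$\langle E[\ge k]\rangle$. So the theorem follows from Theorem \ref{main} and the next lemma.
\end{proof}

The lemma can be extracted from \cite{SR}; we give a direct proof.

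\begin{Lem}
A t-structure on $\tr(E_0,E_1)$ is a Kronecker t-structure of some exceptional pair, or is glued
along an exceptional pair.
\end{Lem}
\begin{proof}
Up to shifts, the exceptional objects are the members $E_i$, $i\in\ZZ$, of the chain of mutations
of the pair. Each $(E_i,E_{i+1})$ is a full exceptional pair as above, $\Hom(E_i,E_j)\ne0$ for
$i\le j$, and the Serre functor takes $E_i$ to $E_{i-2}[1]$.

Suppose that every shift of every $E_i$ lies in $\U$ or in $\V$. If $E_i[k]\in\U$, then
$E_j[k]\in\U$ for $j\ge i$, and $E_j[k+1]\in\U$ for all $j$. So either the t-structure is trivial,
or after a shift some $E_i$, $E_{i+1}$ lie in $\U$ and all $E_j[-1]$ lie in $\V$. Then $\U$
contains the projective representations for $(E_i,E_{i+1})$, and $\V[2]$ contains the injective
ones. So $\U$ is a Kronecker t-structure.

Otherwise we may assume that the truncation triangle $X\to E_i\to Y$ is nontrivial. Regard $E_i$
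as the simple projective representation. It receives a nonzero map from each summand of $X$ and
has a nonzero map to each summand of $Y$. So the triangle comes from an exact sequence
$0\to E_i\to Y\to M\to0$ of representations, with $M=X[1]$ and $\Hom^\bullet(M,Y)=0$. Then $Y$ is
rigid, so it has an exceptional summand. By orthogonality, $Y$ and $M$ are sums of copies of $E_j$
and $E_{j+1}$ for some $j$, with the same shift.

Thus we may assume that $E_j\in\V$ and $E_{j+1}[-1]\in\U$. Take cohomology in the category of
representations for $(E_j,E_{j+1})$. For $W\in\U$ the cohomology in positive degrees is left
orthogonal to $E_j$, so it consists of copies of $E_{j+1}$, and it splits off from $W$. Hence
$\Hom^\bullet(E_{j+1},W)\otimes E_{j+1}\in\U$, and $\U$ is glued along $(E_j,E_{j+1})$.
\end{proof}

The t-structures of the list that are invariant under the shift are those of the form (C) with
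all $k_i$ infinite. This special case is Pirozhkov's theorem \cite{Pi}.

Finally, let $(\Phi,\{\Pi_\vf\}_{\vf\in\Phi})$ be a t-stability in the sense of \cite{GKR}, with
all $\Pi_\vf\ne0$ and $\Pi_\vf[1]=\Pi_{\tau\vf}$. Each partition of $\Phi$ into a lower part
$\Phi_-$ and an upper part $\Phi_+$ defines the t-structure
$\langle\Pi_\vf\mid\vf\in\Phi_+\rangle$ \cite[Lemma 5.1]{GKR}. Stability data on the core of a
bounded t-structure \emph{induce} a t-stability \cite[Proposition 3.4]{GKR}. Given t-stabilities
on the components of a decomposition $(\A,\R)$, we get their \emph{concatenation} by placing all
slopes of $\A$ below all slopes of $\R$.

\begin{Thm}\label{stab}
\begin{enumerate}
\item A t-stability on a del Pezzo surface is either induced by stability data on the core of a
standard t-structure, or all the t-structures that it defines are exceptional.
\item A t-stability on $D^b(\Coh\PP^2)$ with more than one slope is either induced by stability
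data on the core of a bounded t-structure from Theorem \ref{plane}, or is a concatenation along
an exceptional decomposition.
\end{enumerate}
\end{Thm}
\begin{proof}
Suppose that a partition of $\Phi$ defines a bounded t-structure. Then each $\Pi_\vf$ lies in a
shift of its core. Those lying in the core itself form stability data on it, and these induce the
given t-stability. So the first statement follows from Theorem \ref{main}.

For the second, fix $\vf\in\Phi$ and consider the upper parts
\[
\{\psi\mid\psi\ge\tau^n\vf\text{ for some }n\in\ZZ\},\qquad
\{\psi\mid\psi>\tau^n\vf\text{ for all }n\in\ZZ\}.
\]
If the first is $\Phi$ and the second is empty, then $\tau\vf\ne\vf$, and
$\Phi_+=\{\psi\ge\vf\}$ defines a bounded t-structure. Otherwise one of them is proper, nonempty
and $\tau$-invariant. It defines a decomposition $(\V,\U)$ along which the t-stability is a
concatenation. This decomposition is exceptional by Theorem \ref{plane}.
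\end{proof}

\end{document}
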